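\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\g}{{\bf g}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Self-gravitating fronts]{Self-gravitating fronts and the Israel junction conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein equations coupled to a scalar field with a double-well potential, in the limit where the width $\e$ of a domain wall tends to zero and its tension stays fixed. We prove that the limit is governed by Israel's junction conditions. In spherical, planar or hyperbolic symmetry, away from the centre, this holds for all data close in energy to a thin wall, also across horizons and in the presence of radiation. The error is $O(\e)$ for suitable data. Without any symmetry, we prove that every real analytic thin wall is locally a limit of smooth solutions.
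\end{abstract}
\maketitle

\section{introduction}

This paper is about interfaces that are heavy enough to curve the spacetime in which they move. The model problem, for a Lorentzian metric $\g$ and a real field $\phi$ in $1+3$ dimensions, is
\beq\label{model}
\Ric(\g)=\e\, d\phi\otimes d\phi+V(\phi)\,\g,\qquad \e\Box_\g\phi=V'(\phi),\qquad V(\phi)=\frac{(1-\phi^2)^2}{2\e}.
\eeq
A transition between the vacua $\phi=\pm1$ has width about $\e$ and energy $\sigma=\frac43$ per unit area. Its gravitational field therefore survives as $\e\to0$. One expects the limit to consist of two vacuum regions, glued along a timelike hypersurface whose second fundamental form jumps by $-\frac\sigma2$ times the induced metric. These are the junction conditions of Israel \cite{Is}.

We justify this expectation in two settings, for general double-well potentials with wells of unequal depth, and in every spacetime dimension at least four. Theorem \ref{T.sym} is a stability theorem for symmetric spacetimes. It shows that a solution which starts close to a thin wall exists, and stays close, throughout a domain that does not depend on $\e$. Neither the tension nor the speed of the wall is assumed to be small. Theorem \ref{T.an} assumes no symmetry. It shows that near any of its points, a real analytic thin wall is a limit of smooth solutions.

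Our starting point is an idea of Galv\~ao-Sousa and Jerrard \cite{GJ}, who studied accelerating fronts on a {\em given} Lorentzian manifold. They split the nonlinearity into a balanced part and a forcing term. Then, in coordinates that follow the front, they estimate the energy of the balanced part alone, although it is not conserved. The forcing cancels against the mean curvature, up to a defect that this energy controls. In \eqref{model} the metric is unknown, its curvature is of size $1/\e$, and the mean curvature changes by an amount of order one across the front. The key point is that this change is an explicit function of $\phi$. It can therefore be moved into the nonlinearity and treated as one more forcing term. (See Remark \ref{R.key}.)

\smallskip

The thin-wall approximation is a standard tool in cosmology. It underlies the treatment of vacuum decay by Coleman and De Luccia \cite{CDL}, the theory of gravitating walls and false vacuum bubbles \cite{IS,BGG,BKT}, and the motion of branes in anti-de Sitter space \cite{Kr}. These works all concern the symmetric setting of Theorem \ref{T.sym}. Geroch and Traschen \cite{GT} showed that thin walls make sense as distributional solutions. That they arise from the field equations is supported by formal expansions \cite{Wi,GG}, by numerical simulations \cite{DGV}, and by special solutions for which the equations reduce to ODEs, see for example \cite{GMP}. We know of no earlier proof for the initial value problem, even in spherical symmetry.

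On a fixed spacetime, the motion of interfaces was derived by Jerrard \cite{J} and in \cite{GJ}, after conditional results in \cite{BNO}. Sharper descriptions are given in \cite{EJ,dPJM}. With the Einstein equations included, Stuart \cite{St} and Yang \cite{Ya} proved that solitons follow geodesics, in a regime where their effect on the metric vanishes in the limit. Luk and Rodnianski \cite{LR2} obtained {\em null} dust shells as limits of vacuum solutions.

We borrow several further ideas. The first order equations of Section \ref{S.simple} are the superpotential equations of \cite{ST,DFGK}. The functional that confines the front comes from \cite{J}, and we estimate it as in \cite{FLS}. Renormalized unknowns and mixed norms along null lines are familiar from \cite{LR1}. For Theorem \ref{T.an} we build an exponentially accurate approximate solution, so that a crude stability estimate suffices. This device is known from analytic WKB theory \cite{Ge,Th}.

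\smallskip

Here is the plan. Section \ref{S.simple} exhibits the main cancellation in an explicit example, and is not used later. The theorems are stated in Section \ref{S.state}. In Section \ref{S.var} we introduce unknowns adapted to the wall, and Section \ref{S.en} contains the weighted energy estimates for them. Theorems \ref{T.sym} and \ref{T.an} are proved in Sections \ref{S.pf1} and \ref{S.pf2}. The construction of the approximate solution is postponed to Section \ref{S.app}.

\section{the simplest wall}\label{S.simple}

Let $f(\phi)=1-\phi^2$ and $\Phi(\phi)=\phi-\frac13\phi^3$, and replace the potential in \eqref{model} by $V=\frac1{2\e}f^2-\frac34\Phi^2$. We look for a static flat wall, with $\phi=\phi(x)$ and $\g=dx^2+e^{2\rho(x)}\eta$, where $\eta$ is the Minkowski metric on $\R^{1+2}$. The equations become
\[
2\rho''=-\e\phi'^2,\qquad 6\rho'^2=\e\phi'^2-2V,\qquad \e(\phi''+3\rho'\phi')=V'(\phi).
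\]
They are satisfied if
\beq\label{bps}
\phi'-\frac1\e f(\phi)=0,\qquad \rho'+\frac12\Phi(\phi)=0 .
\eeq
Thus $\phi=\tanh(x/\e)$, and in the limit $\rho'$ jumps by $-\frac23=-\frac\sigma2$, as Israel's conditions require.

The mean curvature of the level sets of $x$ is $3\rho'=-\frac32\Phi(\phi)$, which is far from constant in the layer. But its contribution $-\frac32\Phi f$ to the equation for $\phi$ is exactly the derivative of the term $-\frac34\Phi^2$ in $V$. For a moving wall we will take the left-hand sides of \eqref{bps} as unknowns. The first remains small, and the second remains close to a Lipschitz function.

\section{statement of main theorems}\label{S.state}

\subsection{the field equations}
Let spacetime have dimension $n+2$, with $n\ge2$. In suitable units we consider
\beq\label{ES}
\Ric(\g)=\e\,d\phi\otimes d\phi+d\psi\cdot d\psi+\frac2nV(\phi)\g,\qquad \e\Box_\g\phi=V'(\phi),\qquad V=\frac W\e+F .
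\eeq
Here $\psi$ is a wave map into $\R^l$, which carries a smooth Riemannian metric denoted by a dot. It represents radiation, and may be taken constant. We assume that $W,F:\R\to\R$ are smooth and that
\[
W(\pm1)=0,\qquad W>0\mbox{ elsewhere},\qquad W''(\pm1)>0,\qquad F'(\pm1)=0 .
\]

\subsection{splitting the nonlinearity}
Let $f=\sqrt{2W}$ in $[-1,1]$ and $f=-\sqrt{2W}$ elsewhere. This is a smooth function with simple zeros at $\pm1$. Put
\[
\sigma=\int_{-1}^1f,\qquad \Phi(s)=\int_{-1}^sf-\frac\sigma2,\qquad \kappa=\frac{F(1)-F(-1)}\sigma,\qquad\beta=\frac{n+1}n .
\]
There is a unique constant $\lambda$ such that
\beq\label{G}
G:=F-\kappa\Phi+\frac\beta2\Phi^2-\lambda
\eeq
vanishes at both $1$ and $-1$. Since also $G'(\pm1)=0$, the functions
\[
f_1:=G/f,\qquad f_2:=f_1(\kappa-\beta\Phi+f_1'),\qquad f_\e:=f+\e f_1
\]
are smooth and vanish at $\pm1$. The definitions give
\beq\label{alg}
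\frac{ff_\e}\e=\frac{2W}\e+G,\qquad \frac{f_\e^2}{2\e}=\frac W\e+G+\frac\e2f_1^2,
\eeq
and hence
\beq\label{split}
V'=\frac1\e f_\e f_\e'+(\kappa-\beta\Phi)f_\e-\e f_2 .
\eeq
Fix $b>0$ with $\Phi(1+b)>0>\Phi(-1-b)$. For $|s|\le1+b$ and small $\e$,
\beq\label{comp}
\begin{gathered}
c|s\mp1|^2\le\tfrac\sigma2\mp\Phi(s)\le C|s\mp1|^2,\qquad |f_1|+|f_2|\le C|f|,\qquad ff_\e\ge\tfrac12f^2,\\
|F(s)-F(\pm1)|+|G(s)|+f(s)^2\le C|s\mp1|^2 .
\end{gathered}
\eeq
Throughout, $c$ and $C$ denote positive constants independent of $\e$.

\subsection{thin walls}
A {\em thin wall} is a spacetime with a continuous metric $\bar\g$ and a $C^1$ map $\bar\psi$, divided into two sides by a timelike hypersurface $\Gamma$. On the side labelled $\pm$, the fields are smooth up to $\Gamma$ and solve \eqref{ES} with $\phi\equiv\pm1$. On $\Gamma$ we require Israel's conditions
\beq\label{israel}
K^+-K^-=-\frac\sigma n\gamma .
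\eeq
Here $\gamma$ is the induced metric and $K^\pm$ are the second fundamental forms. Our convention is that $K=\frac12\p_x\gamma$ in Gaussian coordinates $dx^2+\gamma$, with $x>0$ on the side $+$.

By \eqref{israel}, the tensor $\bar P:=K^\pm\pm\frac\sigma{2n}\gamma$ does not depend on the sign, and
\[
(\tr K^\pm)^2-|K^\pm|^2=(\tr\bar P)^2-|\bar P|^2\mp\sigma\tr\bar P+\tfrac14\beta\sigma^2 .
\]
By the Gauss equation, the left-hand side equals $\Scal(\gamma)-2F(\pm1)$ plus a term in $d\bar\psi$ that is the same on both sides. Subtracting, we find the law of motion
\beq\label{motion}
\tr\bar P=\kappa .
\eeq
If $\bar\psi$ is constant, the Gauss and Codazzi equations reduce to \eqref{motion} and
\beq\label{wallcon}
\Scal(\gamma)+|\bar P|^2-(\tr\bar P)^2=2\lambda,\qquad\dv\bar P=0 .
\eeq

\subsection{symmetric spacetimes}
Let $\g_k$ be an $n$-dimensional Riemannian metric of constant curvature $k\in\{-1,0,1\}$. We consider
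\[
\g=\Omega^2(-dt^2+dx^2)+r^2\g_k,\qquad \Omega=e^\omega,\quad r=e^\rho,
\]
where $\rho,\omega,\phi,\psi$ depend only on $(t,x)$. Write $\p_\pm=\p_t\pm\p_x$, and let $\Xi$ denote the Christoffel symbols of the target of $\psi$. Then \eqref{ES} consists of the wave equations
\beq\label{red}
\begin{aligned}
\p_+\p_-\rho&=-n\p_+\rho\,\p_-\rho-(n-1)k\Omega^2e^{-2\rho}+\tfrac2n\Omega^2V,\\
\p_+\p_-\omega&=\tfrac{n(n-1)}2(\p_+\rho\,\p_-\rho+k\Omega^2e^{-2\rho})-\tfrac\e2\p_+\phi\,\p_-\phi\\
&\qquad-\tfrac12\p_+\psi\cdot\p_-\psi-(1-\tfrac2n)\Omega^2V,\\
\p_+\p_-\phi&=-\tfrac n2(\p_+\rho\,\p_-\phi+\p_-\rho\,\p_+\phi)-\tfrac1\e\Omega^2V',\\
\p_+\p_-\psi&=-\tfrac n2(\p_+\rho\,\p_-\psi+\p_-\rho\,\p_+\psi)-\Xi(\psi)(\p_+\psi,\p_-\psi),
\end{aligned}
\eeq
and the constraints
\beq\label{con}
C_\pm:=\p_\pm^2\rho+(\p_\pm\rho)^2-2\p_\pm\omega\,\p_\pm\rho+\tfrac1n\big(\e(\p_\pm\phi)^2+\p_\pm\psi\cdot\p_\pm\psi\big)=0 .
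\eeq
Equations \eqref{red} imply $\p_\mp(e^{n\rho}C_\pm)=0$. So it suffices to impose \eqref{con} at $t=0$, with $\p_t^2\rho$ eliminated by means of \eqref{red}.

For a symmetric thin wall we normalize the null coordinates $t\pm x$ so that both equal proper time on $\Gamma$. Then
\beq\label{gauge}
\Gamma=\{x=0\},\qquad\bar\omega(t,0)=0,
\eeq
and \eqref{israel} says that $\bar\rho_x$ and $\bar\omega_x$ both jump by $-\sigma/n$. We fix $0<T<L$ and assume that the thin wall is defined on the closed trapezoid $\D_T$, where
\[
\D_s:=\{(t,x):0\le t\le s,\ |x|\le L-t\}.
\]

Guided by \eqref{bps}, we define
\beq\label{vars}
\begin{aligned}
a_\pm&=\p_\pm\phi\mp\tfrac1\e\Omega f_\e(\phi),&\qquad w_\pm&=\p_\pm\psi,\\
p_\pm&=\p_\pm\rho\pm\tfrac1n\Omega\Phi(\phi),&\qquad q_\pm&=\p_\pm\omega\pm\tfrac1n\Omega\Phi(\phi).
\end{aligned}
\eeq
We define $\bar p_\pm,\bar q_\pm,\bar w_\pm$ for the thin wall in the same way, with $\phi$ replaced by $\sign x$. The junction conditions say precisely that these functions are continuous, and hence Lipschitz, on $\D_T$. A hat denotes a difference, so that $\hat\rho=\rho-\bar\rho$ and so on. Our measure of the distance to the thin wall is
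\begin{gather*}
\mathcal E(t):=\sup_xA^2+\int\Big(|x|\,|\phi-\sign x|^2+\sum_\pm\big(\e a_\pm^2+\hat q_\pm^2\big)\Big)dx,\\
A:=|\hat\rho|+|\hat\omega|+|\hat\psi|+\sum_\pm(|\hat p_\pm|+|\hat w_\pm|),
\end{gather*}
where $x$ ranges over $|x|\le L-t$.

\subsection{main theorems}

\begin{theorem}\label{T.sym}
Let a symmetric thin wall satisfying \eqref{gauge} be given on $\D_T$. There are $\mu_0,C>0$ with the following property. Consider smooth data at $t=0$ that satisfy the constraints, and such that
\[
|\phi|\le1+\tfrac b2,\qquad\mu:=\e+\mathcal E(0)^{1/2}\le\mu_0 .
\]
Then the solution of \eqref{ES} exists and is smooth on all of $\D_T$, and for $0\le t\le T$,\beq\label{c1}
\mathcal E(t)+\int\Big(\e\phi_t^2+x^2\big(\e\phi_x^2+\tfrac1\e W(\phi)\big)\Big)dx\le C\mu^2,\qquad |x|\,|\phi-\sign x|\le C\mu .
\eeq
In addition, for every Lipschitz function $\chi$,
\beq\label{c2}
\Big|\int\chi\,\e\phi_x^2\,dx-\sigma\chi(0)\Big|+\Big|\int\chi\,\tfrac2\e W(\phi)\,dx-\sigma\chi(0)\Big|\le C\mu\|\chi\|_{W^{1,\infty}} .
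\eeq
For every small $\e$ there exist such data with $\mu\le C\e$.
\end{theorem}

For the second theorem, let $U=U_\e$ solve $U'=f_\e(U)$ with $U(0)=0$.

\begin{theorem}\label{T.an}
Assume that $W$ and $F$ are real analytic near $[-1,1]$. Consider a thin wall with $\bar\psi$ constant, and write $\bar\g=dx^2+\bar\gamma(x,z)$ in Gaussian coordinates near a point of $\Gamma$. Assume that $\bar\gamma$ is real analytic up to $x=0$ from each side.

Then there is a neighbourhood of this point, independent of $\e$, on which \eqref{ES} has for every small $\e$ a smooth solution $(\g_\e,\phi_\e)$, with $\psi$ constant, such that
\begin{gather*}
|\g_\e-\bar\g|\le C\e,\qquad|\p(\g_\e-\bar\g)|\le C(\e+e^{-c|x|/\e}),\\
|\phi_\e-U(x/\e)|+\e|\p(\phi_\e-U(x/\e))|\le C\e^2 .
\end{gather*}
\end{theorem}

\subsection{discussion}
Suppose in Theorem \ref{T.sym} that $\bar\psi$ is constant. By Birkhoff's theorem, on the two sides of the thin wall we have
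\[
|\nabla\bar r|^2=N_\pm(\bar r):=k-\frac{2M_\pm}{\bar r^{\,n-1}}-\frac{2F(\pm1)}{n(n+1)}\bar r^2
\]
for constant masses $M_\pm$. Then \eqref{israel} gives the classical equation for the radius $R(t)=\bar r(t,0)$ of the bubble,
\[
\dot R^2+N_-(R)=\Big(\frac{n(N_-(R)-N_+(R))}{2\sigma R}+\frac{\sigma R}{2n}\Big)^2 .
\]
By \eqref{c1}, $r=R(t)+O(\mu)$ at every zero of $\phi(t,\cdot)$. Also $\p_\pm\hat\rho=O(\mu+\mu^2/x^2)$. So away from the wall the Hawking mass converges, and a strictly trapped sphere of the thin wall is trapped for $\g$ when $\mu$ is small. No sign condition on $\p_\pm r$ is needed anywhere.

When $n=2$, $k=0$ and the target of $\psi$ is a suitably scaled hyperbolic plane, \eqref{red} and \eqref{con} are also the equations for metrics with Gowdy symmetry. In that case $\psi$ describes the two polarizations of gravitational waves.

There are many thin walls to which Theorem \ref{T.an} applies. By the Cauchy--Kovalevskaya theorem, every analytic solution $(\gamma,\bar P)$ of \eqref{motion}, \eqref{wallcon} generates one. For example, we may take $\bar P=\frac\kappa{n+1}\gamma$, with $\gamma$ any analytic Lorentzian metric of the appropriate constant scalar curvature. Locally there is such a metric in every analytic conformal class.

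We point out two limitations. In Theorem \ref{T.sym} the radius $\bar r$ is positive on $\D_T$, so we say nothing about the causal future of points where radiation reaches a centre of symmetry. Theorem \ref{T.an} is local, and it constructs particular solutions. Stability under perturbations without symmetry remains open.

\section{adapted variables}\label{S.var}

We now rewrite \eqref{red} in the unknowns \eqref{vars}. The functions $f,\Phi,F,G$ and so on are always evaluated at $\phi$. Set
\[
h_\pm:=\tfrac n2(p_+-p_-)\pm q_\pm-\kappa\Omega .
\]

\begin{lemma}\label{L.eq}
A smooth solution of \eqref{red} satisfies
\begin{align}
\p_\mp a_\pm&=\mp\tfrac\Omega\e f_\e'a_\mp-\tfrac n2(\p_+\rho\,a_-+\p_-\rho\,a_+)+\tfrac\Omega\e f_\e h_\mp+\Omega^2f_2,\label{eq.a}\\
\p_\mp p_\pm&=\mathcal P\pm\tfrac\Omega n\Phi\,\p_\mp\omega+\Big[\pm\tfrac\Omega nfa_\mp-\tfrac1n\Omega^2G\Big],\label{eq.p}\\
\p_\mp q_\pm&=\mathcal Q\pm\tfrac\Omega n\Phi\,\p_\mp\omega\label{eq.q}\\
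&\quad+\Big[\pm\tfrac\Omega nfa_\mp+\tfrac\Omega2f_\e(a_+-a_-)-\tfrac\e2a_+a_-+\Omega^2\big(\tfrac{n-1}nG+\tfrac\e2f_1^2\big)\Big],\nonumber
\end{align}
where
\begin{align*}
\mathcal P&=-n\p_+\rho\,\p_-\rho-(n-1)k\Omega^2e^{-2\rho}+\tfrac2n\Omega^2F,\\
\mathcal Q&=\tfrac{n(n-1)}2(\p_+\rho\,\p_-\rho+k\Omega^2e^{-2\rho})-\tfrac12w_+\cdot w_--(1-\tfrac2n)\Omega^2F .
\end{align*}
For $x\ne0$ the thin wall satisfies \eqref{eq.p} and \eqref{eq.q} without the terms in square brackets. Moreover
\beq\label{hbar}
|\bar h_\pm|\le C|x| .
\eeq
\end{lemma}

\begin{proof}
We substitute $\p_\pm\phi=a_\pm\pm\Omega f_\e/\e$ throughout. By \eqref{alg},
\begin{align*}
\pm\tfrac1n\p_\mp(\Omega\Phi)&=\pm\tfrac\Omega n(\Phi\,\p_\mp\omega+fa_\mp)-\tfrac1n\Omega^2\big(\tfrac{2W}\e+G\big),\\
-\tfrac\e2\p_+\phi\,\p_-\phi&=-\tfrac\e2a_+a_-+\tfrac\Omega2f_\e(a_+-a_-)+\Omega^2\big(\tfrac W\e+G+\tfrac\e2f_1^2\big).
\end{align*}
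When these are inserted in the first two equations of \eqref{red}, the terms $W/\e$ cancel, and we obtain \eqref{eq.p} and \eqref{eq.q}. Next, the third equation of \eqref{red} gives
\[
\p_\mp a_\pm=\mp\tfrac\Omega\e f_\e'a_\mp-\tfrac n2(\p_+\rho\,a_-+\p_-\rho\,a_+)+\tfrac\Omega\e f_\e(n\rho_x\mp\p_\mp\omega)+\tfrac{\Omega^2}\e\big(\tfrac1\e f_\e f_\e'-V'\big).
\]
By \eqref{vars} we have $n\rho_x\mp\p_\mp\omega=h_\mp+\Omega(\kappa-\beta\Phi)$. So \eqref{eq.a} follows from \eqref{split}.

The equations for the thin wall are the special case $\phi\equiv\pm1$. On $x=0$ we have $\bar h_\pm=\tr\bar P-\kappa\pm\bar\omega_t$, which vanishes by \eqref{motion} and \eqref{gauge}. Since $\bar h_\pm$ is Lipschitz, \eqref{hbar} follows.
\end{proof}

Let $Z:=\Phi(\phi)-\frac\sigma2\sign x$ and $|a|:=|a_+|+|a_-|$. Suppose that $|\phi|\le1+b$ and $A\le1$. By \eqref{comp}, $|Z|$ is then comparable to $|\phi-\sign x|^2$, and $|xZ|=-xZ$. Also $\p_\pm\rho$ is bounded. We subtract the equations for the thin wall from those for the solution. The unknowns $q_\pm$ enter linearly, with bounded coefficients. So \eqref{comp}, \eqref{vars} and the last equation of \eqref{red} yield
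\begin{align}
|\p_-\hat\rho|+|\p_-\hat\omega|+|\p_-\hat\psi|&\le C\big(A+|Z|+|\hat q_-|\big),\label{d0}\\
|\p_\mp\hat p_\pm|+|\p_\mp\hat w_\pm|&\le C\big(A+|Z|+|\hat q_\mp|+|fa_\mp|\big),\label{d1}\\
|\p_\mp\hat q_\pm|&\le C\big(A+|Z|+|\hat q_\mp|+|f||a|+\e|a_+a_-|\big).\label{d2}
\end{align}
All the differences are Lipschitz, so these inequalities can be integrated along null lines across $x=0$.

\section{weighted energy estimates}\label{S.en}

By a {\em slice} we mean the intersection of $\D_s$ with a line $t=\mbox{const}$. By a {\em $\pm$ segment} we mean its intersection with a line of direction $\p_\pm$. Every segment starts on $t=0$. We parametrize both kinds of curve by $x$. Define
\[
e_\pm:=\tfrac12\big(\e a_\pm^2+|xZ|\big).
\]
Let $\zeta_1(s)$ be the supremum of $\int(e_++e_-)\,dx$ over all slices and of $\int e_\pm\,dx$ over all $\pm$ segments in $\D_s$. Let
\[
\zeta_2(s):=\sup_{\D_s}A^2,\qquad\zeta_3(s):=\sum_\pm\int_{-L}^L\ \sup_{\D_s\cap\{t\pm x=y\}}\hat q_\pm^2\ dy .
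\]
Note that $\int\hat q_\pm^2\,dx\le\zeta_3(s)$ on every slice and on every $\pm$ segment in $\D_s$.

\begin{proposition}\label{P.en}
Let $\mu$ be small, and suppose that a smooth solution of \eqref{red} on $\D_{s_0}$, $s_0\le T$, satisfies
\beq\label{boot}
|\phi|\le1+b,\qquad\zeta_1(s_0)\le1,\qquad\zeta_2(s_0)\le1 .
\eeq
Then $\zeta_1+\zeta_2+\zeta_3\le C\mu^2$ on $[0,s_0]$, with $C$ independent of $s_0$, $\e$ and the solution.
\end{proposition}

We assume \eqref{boot} for the rest of this section.

\subsection{differential energy inequality}

\begin{lemma}\label{L.flux}
The function $S:=\p_-e_++\p_+e_-$ satisfies
\[
|S|\le C\e|a|^2+C\frac{f^2}\e\big(x^2+\e^2+A^2+\hat q_+^2+\hat q_-^2\big).
\]
\end{lemma}

\begin{proof}
Multiply \eqref{eq.a} by $\e a_\pm$ and add the two equations. The terms containing $f_\e'$ cancel. Since $\p_t|xZ|=-\frac12xf(a_++a_-)$, we obtain
\[
S=\Omega f_\e(h_-a_++h_+a_-)+(a_++a_-)\Big(\e\Omega^2f_2-\tfrac12xf-\tfrac{n\e}2(\p_+\rho\,a_-+\p_-\rho\,a_+)\Big).
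\]
By \eqref{hbar}, $|h_\pm|\le C(|x|+A+|\hat q_\pm|)$. Now use \eqref{comp} and Young's inequality.
\end{proof}

\begin{remark}\label{R.key}
The system has an exactly conserved current, obtained from the differential of the Hawking mass. Its density has no sign in trapped regions, and we make no use of it. As in \cite{GJ}, we work with the energy of the balanced potential $f_\e^2/2\e$, from which we have subtracted its topological lower bound. The remaining force $(\kappa-\beta\Phi)f_\e$ in \eqref{split} cancels against the mean curvature. The constant $\kappa$ accounts for the acceleration of the wall, and $\beta\Phi$ for its own gravitational field.
\end{remark}

\subsection{stability of the profile}

\begin{lemma}\label{L.prof}
On every slice or segment in $\D_s$,
\begin{gather}
\Phi(\phi(x_2))-\Phi(\phi(x_1))\ge-C\zeta_1(s)\quad\mbox{ if }x_1<x_2,\label{mono}\\
\int\frac{f^2}\e\,dx\le C,\qquad\Big(\int|Z|\,dx\Big)^2\le C\int|xZ|\,dx .\label{mass}
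\end{gather}
On every slice,
\beq\label{weight}
\int x^2\frac{f^2}\e\,dx\le C\zeta_1(s).
\eeq
\end{lemma}

\begin{proof}
Let $\alpha=\pm a_\pm$ on a $\pm$ segment, and $\alpha=\frac12(a_+-a_-)$ on a slice. In each case $\int\e\alpha^2\,dx\le2\zeta_1(s)$, and along the curve
\beq\label{bog}
\frac d{dx}\Phi(\phi)=\frac\Omega\e ff_\e+f\alpha\ \ge\ c\frac{f^2}\e-C\e\alpha^2 .
\eeq
Integrating, and recalling that $|\Phi|\le\sigma/2$, we get \eqref{mono} and the first part of \eqref{mass}. For the second part, note that $\int|Z|\le2\sigma y+y^{-1}\int|xZ|$ for all $y>0$, and optimize in $y$.

Finally, $\int x^2\frac d{dx}\Phi(\phi)\,dx=[x^2Z]+2\int|xZ|\,dx$ on a slice. The boundary term is nonpositive, since $Z\le0$ at the right end and $Z\ge0$ at the left end. So \eqref{weight} follows from \eqref{bog}.
\end{proof}

\subsection{weighted energy estimate}

\begin{proof}[Proof of Proposition \ref{P.en}]
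Write $\zeta=\zeta_1+\zeta_2+\zeta_3$.

{\bf Step 1.} We first estimate $\zeta_3$. Integrate \eqref{d2} along the $\mp$ segment $\Lambda=\{t\pm x=y\}$. On $\Lambda$ we have $\int f^2/\e\le C$ by \eqref{mass}, and $\int\e a_\mp^2\le2$ by \eqref{boot}. Hence the Cauchy--Schwarz inequality and \eqref{mass} give
\[
\sup_\Lambda\hat q_\pm^2\le C\hat q_\pm^2(0,\pm y)+C\int_\Lambda\big(A^2+|xZ|+\hat q_\mp^2+\e|a|^2\big)\,dx .
\]
After integration in $y$, the last term becomes an integral over $\D_s$, which we evaluate slice by slice. Thus
\beq\label{z3}
\zeta_3(s)\le C\mu^2+C\int_0^s\zeta(t)\,dt .
\eeq

{\bf Step 2.} Next we estimate $\zeta_1$. On any interval $[x_1+t,x_2-t]$,
\[
\frac d{dt}\int_{x_1+t}^{x_2-t}(e_++e_-)\,dx=\int_{x_1+t}^{x_2-t}S\,dx-2e_+(t,x_1+t)-2e_-(t,x_2-t).
\]
We apply this to $\D_s$ itself, and to the triangle formed by the past of the top point of a segment. It follows that $\zeta_1(s)\le C\mu^2+\iint_{\D_s}|S|$. We bound $S$ by Lemma \ref{L.flux}. For the terms in $\hat q_\pm$, we integrate first along $\mp$ segments and use \eqref{mass}, to get
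\[
\iint_{\D_s}\frac{f^2}\e\hat q_\pm^2\le C\zeta_3(s).
\]
For the other terms we use \eqref{mass} and \eqref{weight} on slices. In view of \eqref{z3}, and since $\e\le\mu$,
\beq\label{z1}
\zeta_1(s)\le C\mu^2+C\int_0^s\zeta(t)\,dt .
\eeq

{\bf Step 3.} Now integrate \eqref{d0} and \eqref{d1} along segments. On a $\mp$ segment,
\[
\int\big(|Z|+|fa_\mp|\big)\,dx\le C\zeta_1(s)^{1/2},\qquad\int|\hat q_\mp|\,dx\le C\zeta_3(s)^{1/2},
\]
by Lemma \ref{L.prof} and the definitions. Therefore
\[
\zeta_2(s)\le C\Big(\mu^2+\zeta_1(s)+\zeta_3(s)+\int_0^s\zeta_2(t)\,dt\Big).
\]
Together with \eqref{z3} and \eqref{z1}, this gives $\zeta(s)\le C\mu^2+C\int_0^s\zeta$. Gr\"onwall's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T.sym}}\label{S.pf1}

\subsection{construction of initial data}
We take $a_\pm=0$ at $t=0$. By \eqref{vars}, the constraint \eqref{con} then reads
\[
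\p_\pm p_\pm=-(\p_\pm\rho)^2+2\p_\pm\omega\,\p_\pm\rho-\tfrac1nw_\pm\cdot w_\pm\pm\tfrac\Omega n\Phi\,\p_\pm\omega-\tfrac1n\Omega^2f_\e f_1 .
\]
Subtracting \eqref{eq.p}, we obtain an expression for $\pm2\p_xp_\pm$ with no singular terms. We add to it the equations
\[
\phi_x=\tfrac\Omega\e f_\e(\phi),\qquad\rho_x=\tfrac12(p_+-p_-)-\tfrac\Omega n\Phi(\phi),\qquad\omega_x=\tfrac12(q_+-q_-)-\tfrac\Omega n\Phi(\phi).
\]
By mollification, choose smooth $q_\pm,\psi,\psi_t$ such that $|\hat q_\pm|+|\hat\psi|+|\hat w_\pm|\le C\e$. We then have a system of ODEs in $x$ for $(\phi,\rho,\omega,p_+,p_-)$. We solve it starting from $x=0$, where we let $\phi=0$ and give the other unknowns their thin-wall values.

As long as $A\le1$, we have $|\phi|<1$ and $|\phi-\sign x|\le Ce^{-c|x|/\e}$. The thin wall satisfies the constraints on each side, so by \eqref{comp} the $x$-derivatives of $\hat\rho,\hat\omega,\hat p_\pm$ are bounded by $C(A+\e+|Z|)$. Since $\int|Z|\le C\e$, Gr\"onwall's inequality gives $A\le C\e$, and the solution exists on $[-L,L]$. Finally set
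\[
\phi_t=0,\qquad\rho_t=\tfrac12(p_++p_-),\qquad\omega_t=\tfrac12(q_++q_-).
\]
These data are smooth, they satisfy the constraints, and $\mathcal E(0)\le C\e^2$.

\subsection{existence on $\D_T$}
Now consider any data as in the theorem. The system \eqref{red} is semilinear in one space dimension. It therefore has a smooth solution on $\D_s$ for small $s$, which continues as long as the unknowns and their first derivatives are bounded.

Such bounds, depending on $\e$, follow from \eqref{boot}. Indeed, the unknowns and the derivatives of $\rho$ and $\psi$ are bounded. The equation for $\phi$ is then linear in $\p_\pm\phi$ with bounded coefficients, so $\p_\pm\phi$ is bounded. Hence $\p_+\p_-\omega$ is bounded, and so is $\p_\pm\omega$.

It remains to see that equality cannot occur in \eqref{boot} when $\mu_0$ is small. For $\zeta_1$ and $\zeta_2$ this is Proposition \ref{P.en}. Suppose that $\phi=1+b$ at some point. On the $+$ segment through this point there is an earlier point, with smaller $x$, at which $\phi=1+\frac b2$. Then \eqref{mono} gives $\Phi(1+b)-\Phi(1+\frac b2)\ge-C\mu^2$. This is false for small $\mu$, because $\Phi$ is strictly decreasing on $[1,\infty)$. The value $-1-b$ is excluded in the same way, using a $-$ segment. Thus the solution exists on $\D_T$, and $\zeta_i(T)\le C\mu^2$ for $i=1,2,3$.

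\subsection{conclusion of proof}
The first estimate in \eqref{c1} follows from these bounds and \eqref{weight}, since $\phi_t=\frac12(a_++a_-)$ and $\phi_x=\frac12(a_+-a_-)+\Omega f_\e/\e$. Next, \eqref{mono} gives $|Z(t,x)|\le|Z(t,x')|+C\mu^2$ for all $x'$ between $x/2$ and $x$. Averaging in $x'$, we find $|Z|\le C\mu^2/x^2$, which is the second estimate in \eqref{c1}.

In particular $Z=O(\mu^2)$ at the ends of each slice. Integrating the equality in \eqref{bog} therefore gives
\[
\int\frac\Omega\e ff_\e\,dx=\sigma+O(\mu).
\]
By \eqref{mass} and \eqref{weight}, $\int|x|f^2/\e\le C\mu$. Also $\Omega=1+O(|x|+\mu)$ and $f_\e=(1+O(\e))f$. Hence $\int f^2/\e=\sigma+O(\mu)$, and the functions $\sqrt\e\,\phi_x$ and $f/\sqrt\e$ differ by $O(\mu)$ in $L^2$. Since $f^2=2W$, these facts imply \eqref{c2}. \qed

\section{Proof of Theorem \ref{T.an}}\label{S.pf2}

\subsection{an approximate solution}
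We choose the coordinates $z=(z^0,\ldots,z^n)$ so that the given point is the origin and $\bar\gamma(0,0)=\eta$, the Minkowski metric. We magnify the coordinates by a factor $1/\delta$ and divide the metric by $\delta^2$, where $\delta$ is small but will be fixed independently of $\e$. The equations become
\beq\label{ESd}
\Ric(\g)=\e\,d\phi\otimes d\phi+\frac2n\delta^2V\g,\qquad\e\Box_\g\phi=\delta^2V' ,
\eeq
and the width of the wall becomes $\theta:=\e/\delta$. From now on $U$ stands for $U(x/\theta)$. For a metric $dx^2+\gamma$ and a field $\phi$ we write
\beq\label{PD}
K=\tfrac12\p_x\gamma,\qquad P=K+\tfrac\delta n\Phi(\phi)\gamma,\qquad D=\phi_x-\tfrac1\theta f_\e(\phi).
\eeq
These are the analogues of \eqref{vars}. For the thin wall, where $\phi=\sign x$, the tensor $\bar P$ is continuous across $x=0$.

\begin{proposition}\label{P.app}
For every sufficiently small $\delta$ there are a box about the origin and $c>0$ as follows. For all small $\e$ there is a smooth pair $\g^a=dx^2+\gamma$, $\phi^a$ on the box such that
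\begin{enumerate}
\item[(a)] $|\gamma-\bar\gamma|+|\p_z(\gamma-\bar\gamma)|+|P-\bar P|\le C\theta$, and $|\phi^a-U|+\theta|\p(\phi^a-U)|\le C\theta^2$;
\item[(b)] $|(\theta\p)^\alpha(\gamma,\phi^a)|\le C_\alpha$ for every multi-index $\alpha$;
\item[(c)] $(\g^a,\phi^a)$ solves \eqref{ESd} up to an error whose $C^j$ norm is at most $C_je^{-c/\theta}$, for every $j$.
\end{enumerate}
\end{proposition}

We prove this in Section \ref{S.app}. Here we correct $(\g^a,\phi^a)$ to an exact solution. We allow $c$ to decrease finitely many times.

\subsection{solving the constraints}
Let $B$ be a fixed ball about the origin in $\{z^0=0\}$, of radius at most $1$ and contained in the box. Let $\mathsf h,\mathsf k$ be the first and second fundamental forms of $B$ for $\g^a$, and let $\pi$ be the normal derivative of $\phi^a$. By (a), for small $\e$,
\[
|\mathsf h-I|+|\p\mathsf h|+|\mathsf k|\le C_0\delta,\qquad\e\pi^2+\delta^2|V(\phi^a)|\le C_0\delta\big(1+\theta^{-1}e^{-c_0|x|/\theta}\big),
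\]
with $C_0,c_0$ independent of $\delta$. We keep $\phi^a$ and $\pi$, and look for exact data of the form $e^{2u}\mathsf h$, $e^{2u}(\mathsf k+\mathcal LY)$. Here $u$ and the one-form $Y$ vanish on $\p B$, and $\mathcal LY$ is the trace-free part of $\nabla_iY_j+\nabla_jY_i$. With a suitable sign convention for $\mathsf k$, the constraint equations are
\begin{gather*}
\begin{aligned}
\Scal(\mathsf h)&-2n\Delta u-n(n-1)|du|^2-\e|d\phi^a|^2\\
&+e^{2u}\big((\tr\mathsf k)^2-|\mathsf k+\mathcal LY|^2-\e\pi^2-2\delta^2V\big)=0,
\end{aligned}\\
\dv(\mathsf k+\mathcal LY)+(n+1)(\mathsf k+\mathcal LY)(\nabla u)-(\tr\mathsf k)\,du-d\tr\mathsf k=\e\pi\,d\phi^a,
\end{gather*}
where all operations refer to $\mathsf h$. By (c), they hold at $(u,Y)=0$ up to an exponentially small error. The linearization there is
\[
(u,Y)\mapsto\big(-2n\Delta u+\mathsf bu-2\,\mathsf k\cdot\mathcal LY,\ \ \dv\mathcal LY+(n+1)\mathsf k(\nabla u)-(\tr\mathsf k)\,du\big),
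\]
where $\mathsf b=2((\tr\mathsf k)^2-|\mathsf k|^2-\e\pi^2-2\delta^2V)$.

We have $\int\sup_z|\mathsf b|\,dx\le C\delta$, with $C$ independent of $\delta$. Hence $\int|\mathsf b|u^2\le C\delta\int u_x^2$ for $u\in H^1_0(B)$. For the Euclidean metric, integration by parts gives $\int|\mathcal LY|^2\ge2\int|\p Y|^2$ on $H^1_0(B)$. So after changing the sign of its second component, the linearized operator is coercive on $H^1_0(B)$, uniformly in $\e$, provided $\delta$ is small. We fix such a $\delta$.

Fix also a large integer $j$. By (b) and elliptic regularity, the inverse maps $H^j$ to $H^{j+2}\cap H^1_0$ with norm at most a power of $1/\theta$. The nonlinear terms involve at most first derivatives of $(u,Y)$ and vanish quadratically, with constants that are again at most powers of $1/\theta$. Since the error is exponentially small, the contraction mapping theorem gives a solution with $\|(u,Y)\|_{H^{j+2}}\le Ce^{-c/\theta}$. It is smooth, by elliptic regularity.

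\subsection{evolution}
We use the wave gauge relative to $\g^a$, in which $\g^{\alpha\beta}(\Gamma(\g)-\Gamma(\g^a))^\nu_{\alpha\beta}=0$. In this gauge \eqref{ESd} becomes a quasilinear system of wave equations. If the data satisfy the constraints and the gauge condition, then a solution of this system solves \eqref{ESd} in the domain of dependence; see \cite[Chapter 14]{Ri}. We take the data just constructed, with the lapse and shift of $\g^a$, and determine the time derivatives of the lapse and shift from the gauge condition.

Pass to the coordinates $y=(x,z)/\theta$ and divide the metric by $\theta^2$. Then \eqref{ESd} reads
\[
\Ric(\g)=\e\,d\phi\otimes d\phi+\tfrac2n(\e W+\e^2F)\g,\qquad\Box_\g\phi=W'+\e F' .
\]
By (b), all derivatives of $(\g^a,\phi^a)$ are now bounded uniformly in $\e$. So the difference $\xi=(\g-\g^a,\phi-\phi^a)$ solves a system
\[
\g^{\alpha\beta}\p_\alpha\p_\beta\xi=\mathcal N(y,\xi,\p\xi)+\mathcal R,\qquad\mathcal N(y,0,0)=0,
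\]
where all derivatives of $\mathcal N$ are uniformly bounded for small $(\xi,\p\xi)$. The source $\mathcal R$ and the initial data are $O(e^{-c/\theta})$ in the norms used below.

Consider the double cone over the rescaled ball whose radius decreases with speed $2$, truncated where the radius has halved. Its sides are spacelike, since $\g$ is close to the Minkowski metric. The standard energy estimate for quasilinear wave equations gives
\[
\|(\xi,\p\xi)(y^0)\|_{H^j}\le Ce^{C_1|y^0|}e^{-c/\theta}
\]
on its sections, as long as the left-hand side is below a fixed small constant, and the smooth solution continues as long as this is so. Here $C_1$ is independent of $\e$. Hence the solution exists in the cone for $|y^0|\le c/(2C_1\theta)$, that is, for $|z^0|\le c/(2C_1)$, and $\xi$ is exponentially small in $C^1$ there. This region is independent of $\e$ in the original coordinates. The estimates of the theorem now follow from (a) and \eqref{PD}. \qed

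\section{Proof of Proposition \ref{P.app}}\label{S.app}

We solve the equations in the $x$ direction. The equation for $\phi$ has modes that grow like $e^{c|x|/\theta}$, so we integrate $D$ inward, toward the wall. This is compatible with analyticity in $z$ only up to degree about $1/\theta$. We discard the higher degrees, at an exponentially small cost.

\subsection{the equations in Gaussian coordinates}
For $\g=dx^2+\gamma$, the tangential part of the Ricci tensor is
\[
\Ric(\gamma)-\p_xK-(\tr K)K+2K\gamma^{-1}K .
\]
By \eqref{alg} and \eqref{PD}, the tangential Einstein equations in \eqref{ESd} are equivalent to
\beq\label{Px}
\begin{aligned}
\p_xP=\mathcal F:={}&\Ric(\gamma)-(\tr K)K+2K\gamma^{-1}P-\e\,\p_z\phi\otimes\p_z\phi\\
&+\tfrac1n\big(\delta fD+\delta^2(G-2F)\big)\gamma .
\end{aligned}
\eeq
Taking the trace, we get
\beq\label{trP}
\p_x\tr P=\mathcal S:=\Scal(\gamma)-(\tr K)^2-\e|\p_z\phi|_\gamma^2+\beta\big(\delta fD+\delta^2(G-2F)\big).
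\eeq
Since $\tr K=\tr P-\delta\beta\Phi$, the splitting \eqref{split} shows that
\beq\label{Dx}
\begin{aligned}
\tfrac1\delta(\e\Box_\g\phi-\delta^2V')={}&\theta D_x+f_\e'(\phi)D+(\tr P-\delta\kappa)f_\e(\phi)\\
&+\theta\big(D\tr K+\Box_\gamma\phi+\delta^2f_2(\phi)\big).
\end{aligned}
\eeq

We will arrange that $\phi=0$ on $x=0$. Let $\gamma_0,P_0$ denote the values of $\gamma,P$ there, and put $\tau=\tr P_0-\delta\kappa$. By \eqref{G} and \eqref{alg}, the Codazzi and Gauss constraints on $x=0$ are $\mathcal C=0$ and $\mathcal G=0$, where
\begin{align*}
\mathcal C&:=\dv_{\gamma_0}P_0-d\tau,\\
\mathcal G&:=\Scal(\gamma_0)+|P_0|^2-(\tr P_0)^2-2\delta^2\lambda+2\delta\Phi(0)\tau\\
&\qquad+2\delta f_\e(0)D(0^+)+\e D(0^+)^2+\e\delta^2f_1(0)^2 .
\end{align*}
Here $D(0^+)$ is the trace of $D$ from $x>0$. We use the ansatz
\beq\label{ansatz}
\gamma_0=e^{2u}\bar\gamma_0,\qquad P_0=e^{2u}\Big(\bar P_0+\mathcal LY+\frac\tau{n+1}\bar\gamma_0\Big),\qquad\phi=U+\theta v,
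\eeq
where $u,Y,\tau$ depend only on $z$, and $\mathcal L$ now refers to $\bar\gamma_0$.

\subsection{spaces of power series}
We use the method of majorants in Banach algebra form, as in \cite{Wa}. Let $s=\frac1{2n}$. For a homogeneous polynomial $p(z)$ of degree $m$, put
\[
|p|:=\frac1{m!}\max_{|\alpha|=m}s^{\alpha_0}|\p^\alpha p| .
\]
This is the least constant such that $p$ is majorized, coefficient by coefficient, by $|p|(z^0/s+z^1+\cdots+z^n)^m$. Hence $|pp'|\le|p||p'|$ and $|\p_zp|\le Cm|p|$.

Let $\ell>0$ be small. Consider series $h=\sum_mh_m(x)$, where $h_m(x)$ is homogeneous of degree $m$ in $z$, and is continuous in $x$ on $[-\ell,0]$ and on $[0,\ell]$ separately. For $j\ge0$ let $X_j$ be the space with norm
\[
\|h\|_j:=\sum_m(1+m)^j\sup_xe^{-m|x|/\ell}|h_m(x)| ,
\]
and let $X^0_j$ consist of its elements that do not depend on $x$. These are Banach algebras, and
\beq\label{ops}
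\|\p_zh\|_j\le C\|h\|_{j+1},\qquad\Big\|\int_0^xh\Big\|_{j+1}\le2\ell\|h\|_j .
\eeq
If $\chi$ depends only on $x$, then also
\beq\label{ops2}
\Big\|\int_0^x\chi h\Big\|_j\le\|\chi\|_{L^1}\|h\|_j,\qquad\Big\|\chi\int_0^xh\Big\|_j\le\|x\chi\|_{L^\infty}\|h\|_j .
\eeq
By Cauchy's estimates, $\|\bar\gamma-\eta\|_j+\|\bar P\|_j\le C_j\delta$ for small $\delta$. Until the parameters are fixed below, constants are independent of $\ell$ and $\delta$.

The operator $\Box_\eta$ has a bounded right inverse $E:X^0_j\to X^0_{j+2}$. Indeed, for $p$ of degree $m$, define $Ep$ of degree $m+2$ by $\p^\alpha Ep=0$ for $\alpha_0\le1$, and
\[
\p^\alpha\p_0^2Ep=\sum_{i\ge1}\p^\alpha\p_i^2Ep-\p^\alpha p\qquad\mbox{ for }|\alpha|=m .
\]
Then $(m+2)!\,|Ep|\le ns^2(m+2)!\,|Ep|+s^2m!\,|p|$, so that $|Ep|\le|p|/((m+1)(m+2))$. It follows that the flat version of $\dv\mathcal L$, namely
\[
\mathcal L_0Y:=\Box_\eta Y+\tfrac{n-1}{n+1}\,d\dv_\eta Y,
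\]
has the bounded right inverse $E_1h:=Eh-\frac{n-1}{2n}\,dE\dv_\eta Eh$, from $X_0^0$ to $X_2^0$.

Next, let $\Pi$ be the projection onto degrees $m\le\nu/\theta$, where $\nu$ is small and $\theta\le\nu$. Then
\beq\label{bern}
\theta\|\Pi h\|_{j+1}\le2\nu\|h\|_j .
\eeq
Write $\varpi(x)=f_\e(U)$. We have $\theta\varpi'=f_\e'(U)\varpi$. The coefficient $f'_\e(U)$ is bounded, and $\pm f'_\e(U)\le-c$ for $\pm x\ge C\theta$. Hence
\[
\varpi(x')/\varpi(x)\le Ce^{-c|x'-x|/\theta}\qquad\mbox{ if $x$ lies between $0$ and $x'$.}
\]
Define
\[
\mathcal Ah(x)=\frac1\theta\int_0^x\frac{\varpi(x)}{\varpi(x')}h(x')\,dx',\qquad
\mathcal Bh(x)=-\frac1\theta\int_x^{\pm\ell}\frac{\varpi(x')}{\varpi(x)}h(x')\,dx'\quad(\pm x>0).
\]
These satisfy $(\theta\p_x-f_\e'(U))\mathcal Ah=h$ and $(\theta\p_x+f_\e'(U))\mathcal Bh=h$ on each side of $x=0$. The operator $\mathcal A$ is uniformly bounded on $X_1$. So is $\mathcal B$ on $\Pi X_1$, provided $\nu\le c\ell/2$, because the ratio of the weights at $x$ and $x'$ is then at most $e^{c|x-x'|/2\theta}$. Finally, $\mathcal Bh$ is continuous at $x=0$ if and only if $\int_{-\ell}^\ell\varpi h\,dx=0$.

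\subsection{the fixed point}
We regard $u,\tau,Y,D,\gamma,P,v$ as independent unknowns. We define $\gamma_0,P_0,\phi$ by \eqref{ansatz}, and $K=P-\frac\delta n\Phi(\phi)\gamma$. Put
\begin{align*}
H:={}&-f_\e(\phi)\int_0^x\mathcal S-\big(f_\e(\phi)-\varpi\big)\tau-\big(f_\e'(\phi)-f_\e'(U)\big)D\\
&-\theta\big(D\tr K+\theta\,\Box_\gamma\Pi v+\delta^2f_2(\phi)\big).
\end{align*}
We solve the following system, which is arranged in three groups:
\begin{align*}
\mbox{(I)}\quad&u=E\big(\Box_\eta u+\tfrac1{2n}\mathcal G\big),\qquad\tau=\Big(\int_{-\ell}^\ell\varpi^2dx\Big)^{-1}\int_{-\ell}^\ell\varpi\,\Pi H\,dx;\\
\mbox{(II)}\quad&Y=E_1(\mathcal L_0Y-\mathcal C),\qquad D=\mathcal B(\Pi H-\tau\varpi);\\
\mbox{(III)}\quad&\gamma=\gamma_0+2\int_0^xK,\qquad P=P_0+\int_0^x\mathcal F,\\
&v=\mathcal A\Big(D+\tfrac1\theta\big(f_\e(\phi)-\varpi-\theta f_\e'(U)v\big)\Big).
\end{align*}
The spaces are
\[
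u,Y\in X^0_2,\quad\tau\in\Pi X^0_1,\quad D\in\Pi X_1,\quad\gamma-\bar\gamma\in X_2,\quad P-\bar P,\ v\in X_1 .
\]

{\bf Step 1.} Consider the set on which all these norms are at most $\varrho$, for $\varrho$ small. We claim that each right-hand side is Lipschitz there, with constant $C$ in the unknowns of earlier groups, and with constant $C(\varrho+\delta+\ell+\nu)$ in all the others.

By analyticity, each of the functions $f_\e,f_\e',f,f_2,\Phi,F,G$, evaluated at $U+\theta v$, depends on $v\in X_1$ with Lipschitz constant $C\theta$. By \eqref{ops}, $\mathcal F$ and $\mathcal S$ are Lipschitz with values in $X_0$, and $K$ is Lipschitz with values in $X_1$. The gain $2\ell$ in \eqref{ops} then proves the claim for $\gamma$ and $P$. The nonlinear term in the equation for $v$ has Lipschitz constant $C\theta$, which proves it for $v$.

Next, $\Pi H\in X_1$ has Lipschitz constant $C\nu$. Indeed, since $|x\varpi|\le C\theta$, we deduce from \eqref{ops2} and \eqref{bern} that
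\[
\Big\|\Pi\Big(\varpi\int_0^xh\Big)\Big\|_1\le C\nu\|h\|_0,\qquad\theta^2\|\Box_\gamma\Pi v\|_1\le C\nu^2\|v\|_1 ,
\]
and similarly for differences in $\gamma$. All the other terms in $H$ carry a factor $\theta$. Also $\int\varpi^2\ge c\theta$ when $\theta\le\ell$, and $\int\varpi\,e^{m|x|/\ell}\le C\theta$ for $m\le\nu/\theta$. This proves the claim for $\tau$ and $D$.

Finally, recall that
\[
\Scal(\gamma_0)=e^{-2u}\big(\Scal(\bar\gamma_0)-2n\Box_{\bar\gamma_0}u-n(n-1)|du|^2\big).
\]
Thus $\mathcal G+2n\Box_\eta u$ has Lipschitz constant $C(\varrho+\delta)$ with values in $X^0_0$. The same is true of $\mathcal C-\mathcal L_0Y+\frac n{n+1}d\tau$. This proves the claim for $u$ and $Y$.

{\bf Step 2.} We weight the norms of the three groups by $1$, $M^{-1}$ and $M^{-2}$. The map defined by the right-hand sides then has Lipschitz constant at most
\[
C/M+CM^2(\varrho+\delta+\ell+\nu).
\]
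We fix $M$ large, and then $\varrho,\ell,\nu$ small with $\nu\le c\ell/2$, so that this is at most $\frac12$ for all small $\delta$.

Now evaluate the map at the point where $\gamma=\bar\gamma$, $P=\bar P$ and the other unknowns vanish. By the rescaled forms of \eqref{motion} and \eqref{wallcon}, we have $\mathcal C=0$ and $\mathcal G=O(\theta)$. At this point $\mathcal S$ is bounded in $X_1$, so $\|H\|_1\le C\theta$ by \eqref{ops2}. The thin wall solves the equations for $\gamma$ and $P$ with $\sign x$ in place of $U$. Since $\|U-\sign x\|_{L^1}\le C\theta$, the errors in these equations are also $O(\theta)$, again by \eqref{ops2}. So the map moves this point by $O(\theta)$. For small $\e$ it therefore has a fixed point at distance $O(\theta)$ from it.

At the fixed point, $\mathcal G=\mathcal C=0$. Group (III) gives \eqref{PD} and \eqref{Px}, and $\phi=0$ on $x=0$. The equation for $\tau$ says that $D$ is continuous at $x=0$. We put $\g^a=dx^2+\gamma$ and $\phi^a=\phi$.

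Let $X_j'$ be defined like $X_j$, with an additional weight $2^{-m}$. Its elements converge on a fixed box, on which (a) follows at once. The equations express $\theta\p_x$ of $\gamma,P,v,D$ and $U$ in terms of these functions, their $z$-derivatives, $\Pi$, and $\int_0^x\mathcal S$. We differentiate them repeatedly, reducing the radius of convergence a little each time. This shows that all the derivatives $(\theta\p_x)^i$ are continuous across $x=0$ and bounded in every $X_j'$, which proves (b).

\subsection{estimate of the error}
By \eqref{trP}, $\tr P-\delta\kappa=\tau+\int_0^x\mathcal S$. So \eqref{Dx} and the equation for $D$ give
\[
\mathfrak e:=\e\Box_{\g^a}\phi-\delta^2V'=\delta\big((\Pi-1)H+\theta^2\Box_\gamma(1-\Pi)v\big).
\]
Both $H$ and $v$ are bounded in $X_0$, and $1-\Pi$ retains only degrees $m>\nu/\theta$. Therefore $\|\mathfrak e\|_{X_0'}\le Ce^{-c/\theta}$.

The tangential Einstein equations hold exactly. Let $\mathcal H$ and $\mathcal M$ be the $xx$ and $xz$ components of the difference between the Einstein tensor and the stress tensor. The tangential part of this difference is then $-\mathcal H\gamma$, and the Bianchi identity reads
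\begin{align*}
\p_x\mathcal H+2(\tr K)\mathcal H+\dv_\gamma\mathcal M&=-\mathfrak e\,\phi_x,\\
\p_x\mathcal M+(\tr K)\mathcal M-\p_z\mathcal H&=-\mathfrak e\,\p_z\phi .
\end{align*}
Both $\mathcal H$ and $\mathcal M$ belong to $X_0\subset X_1'$. They vanish at $x=0$, because $\mathcal G=\mathcal C=0$. The estimates \eqref{ops} also hold in the spaces $X_j'$, so
\[
\|(\mathcal H,\mathcal M)\|_{X_1'}\le C\ell\|(\mathcal H,\mathcal M)\|_{X_1'}+C\theta^{-1}e^{-c/\theta}.
\]
We may assume that $\ell$ was chosen with $C\ell\le\frac12$. Thus all the errors in \eqref{ESd} are exponentially small on the box. By (b), each of their derivatives is bounded by a power of $1/\theta$. Interpolating, and decreasing $c$ once more, we obtain (c). \qed

\end{document}
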